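# Cohomology and extensions of reciprocity sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cohomology presheaves of a reciprocity sheaf over a perfect field have reciprocity, as conjectured by Kahn, Saito and Yamazaki. The proof uses a trace map along arbitrary modifications of the boundary and needs no resolution of singularities. We also characterize reciprocity sheaves by three conditions that do not mention transfers, and deduce that they are closed under extensions among Nisnevich sheaves with transfers.

## 1. Introduction

Let $k$ be a perfect field. Voevodsky's construction of motives over $k$ uses two properties of $\mathbf A^1$-invariant Nisnevich sheaves with transfers. The first is elementary: they are stable under extensions. The second is a deep theorem: their cohomology presheaves are again $\mathbf A^1$-invariant [Voe00, Thm. 5.6].

Many basic sheaves with transfers are not $\mathbf A^1$-invariant, for example $\mathbf G_a$, $\Omega^j$ and $W_n\Omega^j$. To include them, Kahn, Saito and Yamazaki [KSY16] introduced the weaker condition of *reciprocity*. It asks that every section have a modulus, as maps from curves to commutative algebraic groups do by the theorem of Rosenlicht and Serre. There are two versions, the category $\mathbf{Rec}$ of [KSY16] and its subcategory $\mathbf{RSC}$ of [KSY22]. They contain the same Nisnevich sheaves, and these form the category $\mathbf{RSC}_{\rm Nis}$ of reciprocity sheaves.

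The analogues of both properties were left open. Stability under extensions is [KSY16, Question 1], and the statement on cohomology is the second part of [KSY16, Conjecture 1]. The first part of that conjecture, on the Cousin complex, was proved by Saito [Sai20]. Our main goal is to prove the second.

**Theorem 1.1** (see Section 4). *Let $F\in\mathbf{RSC}_{\rm Nis}$ and $i\ge0$. The presheaves $H^i_{\rm Zar}(-,F)$ and $H^i_{\rm Nis}(-,F)$ coincide and belong to $\mathbf{RSC}$, hence to $\mathbf{Rec}$.*

The comparison of the two topologies follows formally from [Sai20] and [CTHK97]. The new assertion is reciprocity.

The closest earlier result is also due to Saito. A reciprocity sheaf $F$ extends to a sheaf $\widetilde F$ on modulus pairs, and he showed that on normal crossing pairs its cohomology is invariant under product with $\overline\square=(\mathbf P^1,\infty)$ [Sai20, Thm. 0.6]. This led to projective bundle formulas and to pushforwards between smooth schemes [BRS22].

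It does not suffice for Theorem 1.1. The homotopies that define a modulus are correspondences on $S\times\mathbf A^1$, and they become finite at infinity only on a modification of $S\times\mathbf P^1$, which may be singular. Invariance of cohomology under modifications was asked for in [KMSY21, Questions 1 and 2]. Koizumi [Koi23] gave a sufficient condition for blow-up invariance, but Rülling and Saito [RS22] showed that it fails in general in positive characteristic. We prove a substitute.

**Theorem 1.2** (see Theorem 3.1). *Let $F\in\mathbf{RSC}_{\rm Nis}$, let $Y$ be smooth, and let $D$ be an effective Cartier divisor on $Y$ with smooth support. For every modification $\pi\colon W\to Y$ of $(Y,D)$, the map*
$$\widetilde F_{(Y,D)}\longrightarrow R\pi_*\widetilde F_{(W,\pi^*D)}$$
*has a left inverse in the derived category of Nisnevich sheaves on $Y$.*

The left inverse comes from the class of a graph in local cohomology, as in the work of Chatzistamatiou and Rülling on the structure sheaf [CR15]. As in [BRS22], we twist the sheaf using the cancellation theorem of Merici and Saito [MS23]. The difficulty is to show that the class has no poles along the exceptional divisors. We do this by deforming a tubular neighbourhood of the graph until it becomes quasi-finite at a given divisor.

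We then turn to extensions. The key is the following criterion, whose terms are defined in §5.1.

**Theorem 1.3** (see Theorem 5.2). *A Nisnevich sheaf with transfers has reciprocity if and only if it is unramified, $\mathbf P^1$-invariant and uniformly continuous. In particular, reciprocity depends only on the underlying sheaf of abelian groups.*

Uniform continuity is a valuative form of the bound on ramification used by Abbes and T. Saito [AS11]. Rülling and S. Saito [RS22] used that bound to compute the moduli of sections of a sheaf already known to have reciprocity. Here it serves to prove that moduli exist.

**Theorem 1.4** (see Corollary 5.7). *The category $\mathbf{RSC}_{\rm Nis}$ is a Serre subcategory of the category of Nisnevich sheaves with transfers.*

This answers [KSY16, Question 1], and its repetition in [KSY22, §2.2], for sheaves and for separated presheaves. We do not settle that question for arbitrary presheaves.

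### 1.1. Outline

Section 2 collects the results that we quote. In Section 3 we construct the trace and prove Theorem 1.2, and in Section 4 we deduce Theorem 1.1. Section 5 is independent of Sections 3 and 4 and contains the proofs of Theorems 1.3 and 1.4.

**Conventions.** The field $k$ is perfect throughout. Cohomology is taken in the Nisnevich topology unless we say otherwise. Presheaves on smooth schemes are extended by colimits to essentially smooth schemes. For a local ring $A$, we write $A\{t\}$ for the henselization of $A[t]$ at $(\mathfrak m_A,t)$.

## 2. Reciprocity sheaves and their twists

In this section we recall the definitions and state the results needed later.

### 2.1. Modulus pairs

Let $\mathbf{Sm}$ be the category of smooth separated $k$-schemes of finite type. Let $\mathbf{PST}$ and $\mathbf{NST}$ be the categories of presheaves and of Nisnevich sheaves with transfers on it.

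A *modulus pair* $(X,D)$ consists of a separated $k$-scheme of finite type and an effective Cartier divisor whose complement, the *interior*, is smooth. Modulus pairs form a category $\underline{\mathbf M}\mathbf{Cor}$ [KMSY21]. The morphisms $(X,D)\to(X',D')$ are generated by the prime finite correspondences between the interiors whose closure is proper over $X$ and satisfies $D\ge D'$ after normalization. One puts
$$(X,D)\otimes(X',D')=(X\times X',\,D\times X'+X\times D').$$
We call $(X,D)$ *smooth* if $X$ and the reduced support $|D|$ are smooth. A *modification* of $(X,D)$ is a proper morphism $W\to X$ that is an isomorphism over the interior and along which $D$ pulls back to a Cartier divisor.

Let $F\in\mathbf{PST}$, and let $(\overline X,D)$ be a proper modulus pair with interior $X$. A section $a\in F(X)$ *has modulus* $(\overline X,D)$ if
$$i_0^*Z^*a=i_1^*Z^*a\ \text{ in }F(S)$$
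for all $S\in\mathbf{Sm}$ and all $Z\in\underline{\mathbf M}\mathbf{Cor}((S,\emptyset)\otimes\overline\square,(\overline X,D))$. Here $i_0,i_1\colon S\to S\times\mathbf A^1$ are the sections $0$ and $1$. By definition, $F\in\mathbf{RSC}$ if every section has a modulus. We use the following facts from [KSY22, §2] and [Sai20, Thm. 0.1 and §1].

* If $a$ has some modulus, then for any such $(\overline X,D)$ it has modulus $(\overline X,nD)$ for large $n$.
* A presheaf with transfers generated by sections that have a modulus lies in $\mathbf{RSC}$.
* The category $\mathbf{RSC}$ is stable under subobjects, quotients and Nisnevich sheafification.

Let $F\in\mathbf{RSC}_{\rm Nis}$, and let $(X,D)$ be any modulus pair. We write $\widetilde F(X,D)\subset F(X\setminus|D|)$ for the group of sections that have a modulus $(\overline X,\overline D+B)$ with $X=\overline X\setminus|B|$ and $\overline D|_X=D$. This defines a $\overline\square$-invariant object $\widetilde F$ of the category $\underline{\mathbf M}\mathbf{NST}$ of modulus sheaves with transfers [KSY22, Prop. 2.3.7, Thm. 2.4.1]. In particular, it gives a Nisnevich sheaf $\widetilde F_{(X,D)}$ on $X$. We have $\widetilde F(X,\emptyset)=F(X)$ and
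$$F(X\setminus|D|)=\bigcup_n\widetilde F(X,nD).\tag{2.1}$$
Once a pair $(Y,D)$ is fixed, every $Y$-scheme $T$ that we consider carries the pullback of $D$, and we write simply $\widetilde F_T$, $\widetilde F(T)$ and $H^q(T,\widetilde F)$.

### 2.2. Cohomology

**Theorem 2.1** ([Sai20, Thms. 0.5 and 0.6]). *Let $F\in\mathbf{RSC}_{\rm Nis}$ and let $(Y,D)$ be a smooth pair.*

1. *If $y\in Y$ has codimension $c$, then $H^q_y(Y,\widetilde F)=0$ for $q\ne c$.*
2. *Pullback gives $H^q(Y,\widetilde F_{(Y,D)})\cong H^q(Y\times\mathbf P^1,\widetilde F_{(Y,D)\otimes\overline\square})$ for all $q$.*

In particular, a section of $\widetilde F_Y$ is determined by its values at the generic points, and $F(Y\times\mathbf P^1)=F(Y)$.

Let $V\subset Y$ be closed of pure codimension $m$. By (1) and the coniveau spectral sequence, the local cohomology sheaves $\mathcal H^q_V(\widetilde F_Y)$ vanish for $q<m$, and there is an exact sequence
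$$0\to H^m_V(Y,\widetilde F)\to\bigoplus_{\eta\in V^{(0)}}H^m_\eta(Y,\widetilde F)\xrightarrow{(\partial_p)}\bigoplus_{p\in V^{(1)}}H^{m+1}_p(Y,\widetilde F).\tag{2.2}$$
We call an element of the middle group *regular at $p$* if $\partial_p$ kills it. By excision, this means that it extends to a class with support in $V$ over the henselization $Y^h_p$.

**Theorem 2.2** ([KMSY21, Thm. 2]). *Let $\mathcal X=(X,D)$ be a modulus pair and put $\mathbb H^i(\mathcal X)=\operatorname{Ext}^i_{\underline{\mathbf M}\mathbf{NST}}(\mathbb Z_{\rm tr}(\mathcal X),\widetilde F)$. There is a canonical isomorphism*
$$\mathbb H^i(\mathcal X)\cong\varinjlim_W H^i(W,\widetilde F_W),$$
*where $W$ runs over the modifications of $\mathcal X$.*

Thus the colimit is a presheaf on $\underline{\mathbf M}\mathbf{Cor}$. On pairs $(X,\emptyset)$ it is $H^i(-,F)$ with its usual transfers, and the morphism $(X\setminus|D|,\emptyset)\to\mathcal X$ induces restriction to the interior.

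### 2.3. Twists and symbols

Let $\mathcal G=(\mathbf P^1,0+\infty)$. The contraction $\gamma\widetilde F(\mathcal X)$ is the kernel of the restriction $\widetilde F(\mathcal X\otimes\mathcal G)\to\widetilde F(\mathcal X)$ to the point $1$. Equivalently, $\gamma\widetilde F$ is the internal Hom from $\widetilde{\mathbf G}_m$ to $\widetilde F$ [MS23, §2].

**Proposition 2.3** (Merici–Saito). *For every $F\in\mathbf{RSC}_{\rm Nis}$ there is $F_1\in\mathbf{RSC}_{\rm Nis}$ with $\gamma\widetilde F_1\cong\widetilde F$.*

*Proof.* Let $F_1=F\langle1\rangle$ be the twist of [MS23]. By [MS23, Thm. 0.2] we have $F\cong\underline{\operatorname{Hom}}_{\mathbf{PST}}(\mathbf G_m,F_1)$. This identifies $\gamma\widetilde F_1(X,D)$ with a subgroup of $F(X\setminus|D|)$.

By [MS23, Thm. 0.4], the contraction of the subobject $\widetilde F\otimes\widetilde{\mathbf G}_m$ of $\widetilde F_1$ is $\widetilde F$. So this subgroup contains $\widetilde F(X,D)$. Conversely, each of its elements lies in $\widetilde F_1((\overline X,\overline D+B)\otimes\mathcal G)$ for some compactification as in §2.1. Since $\widetilde F_1$ is $\overline\square$-invariant, the corresponding section of $F$ has modulus $(\overline X,\overline D+B)$. ∎

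Fix $m\ge1$. Iterating the proposition gives $G=\widetilde F_m$ with $\gamma^mG\cong\widetilde F$. We may therefore view $b\in\widetilde F(R,D)$ as a section of $G$ on $(R,D)\otimes\mathcal G^{\otimes m}$. Pulling it back along units $t_1,\dots,t_m$ of $R$ gives a symbol $b\{t_1,\dots,t_m\}\in G(R,D)$, which is multiplicative in each $t_j$.

Now let $t_1,\dots,t_m$ be functions on $R$ with common zero set $V$. The symbol is defined on $R[1/t_1\cdots t_m]$, and we denote its Čech boundary by
$$[b\,|\,t]=[b\,|\,t_1,\dots,t_m]\in H^m_V(R,G).$$
This class does not change when $t_j$ is multiplied by a unit of $R$. Indeed, the two symbols differ by a section that extends across $t_j=0$.

## 3. The trace along a modification

The goal of this section is the following result.

**Theorem 3.1.** *Let $F\in\mathbf{RSC}_{\rm Nis}$, let $(Y,D)$ be a smooth pair, and let $\pi\colon W\to Y$ be a modification. Then $\widetilde F_Y\to R\pi_*\widetilde F_W$ has a left inverse.*

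We keep the notation $G$ of §2.3. Let $P=Y\times(\mathbf P^1)^m$, with coordinates $z_1,\dots,z_m$ on the second factor and projection $\mathrm{pr}\colon P\to Y$.

### 3.1. A preliminary result

The first part of the next lemma is a case of the projective bundle formula of [BRS22]. We include the proof because we need the explicit map.

**Lemma 3.2.**

1. *We have $R^q\mathrm{pr}_*G_P=0$ for $q>m$, and $b\mapsto[b\,|\,z]$ induces an isomorphism $\kappa\colon\widetilde F_Y\to R^m\mathrm{pr}_*G_P$.*
2. *Let $K$ be a function field over $k$, $b\in F(K)$ and $f\in K^m$. Then the image of $[b\,|\,z-f]$ in $H^m((\mathbf P^1)^m_K,G)$ is $\kappa(b)$.*

*Proof.* (1) Suppose first that $m=1$. For a divisor $\Delta$ on $\mathbf P^1$, write $G_\Delta=G_{(Y,D)\otimes(\mathbf P^1,\Delta)}$. Theorem 2.1(2) gives $R\mathrm{pr}_*G_0=R\mathrm{pr}_*G_\infty=G_Y$. The sheaf
$$Q=G_0/G_\emptyset=G_{0+\infty}/G_\infty$$
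is supported on $Y\times0$, so it has no higher direct images.

The first description of $Q$ gives $\mathrm{pr}_*G_\emptyset=G_Y$, $R^1\mathrm{pr}_*G_\emptyset=\mathrm{pr}_*Q$, and vanishing in higher degrees. The second gives $\mathrm{pr}_*Q=(\gamma G)_Y$. Up to sign, the resulting isomorphism is $\kappa$. The general case follows by projecting off one factor at a time and using the Leray spectral sequence.

(2) Apply (1) to $Y_1=(\mathbf P^1)^m_K$, with empty modulus and coordinates $y_j$. On $Y_1\times(\mathbf P^1)^m$, choose local equations $t_j$ of the divisors $y_j=z_j$. The classes $[b\,|\,t]$ do not depend on these choices, so they glue to a class in $H^m$ supported on the diagonal. Under $\kappa^{-1}$ this class gives an element of $F(Y_1)=F(K)$. Its values at $y=f$ and $y=0$ are therefore equal, which is the assertion. ∎

### 3.2. The class of a graph

Assume that $Y$ is connected of dimension $n\ge1$. Let $f_1,\dots,f_m\in k(Y)^\times$, and let $V\subset P$ be the closure of the graph of $f=(f_j)$. We regard $\mathcal H=\mathcal H^m_V(G_P)$ as a Nisnevich sheaf on $V$.

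Let $V'$ be étale over $V$, and let $\operatorname{Spec}K$ be a generic point of $V'$. Then $K$ is finite separable over $k(Y)$. The stalk of $\mathcal H$ at this point is the local cohomology of $(\mathbf P^1)^m_K$ at the rational point $f$. Each $b\in F(K)$ thus defines an element
$$\operatorname{cl}(b)=[b\,|\,z-f]$$
of the stalk. It does not change if $z_j$ and $f_j$ are replaced by their inverses, since this multiplies $z_j-f_j$ by a unit near the point $f$.

**Proposition 3.3.** *Let $b$ be a section of $F$ on the generic points of $V'$. Suppose that every point of codimension one in the normalization of $V'$ has a smooth open neighbourhood $V_0$ with $b\in\widetilde F(V_0)$. Then $\operatorname{cl}(b)\in\mathcal H(V')$.*

*Proof.* By (2.2), we must show that $\operatorname{cl}(b)$ is regular at each point $p\in V'$ of codimension one.

*Step 1: local coordinates.* We may replace $V'$ by a Nisnevich neighbourhood of $p$. So we may assume that $V'=V\times_PP'$ with $P'$ affine and étale over $P$, and that every irreducible component of $V'$ is unibranch at $p$. It suffices to treat one component $B_0$ at a time. Let $g\colon V_0\to B_0$ be its normalization, and let $E\subset V_0$ be the closure of the unique point over $p$.

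The image $y\in Y$ of $p$ is not the generic point. Choose étale coordinates $x=(x_1,\dots,x_n)$ near $y$ such that $x_n(y)=0$ and $D$ is defined by $x_n^e$ for some $e\ge0$. After inverting some of the $z_j$, we may assume that they are all finite at $p$. Shrinking $P'$ around $p$, we arrange the following:

* the map $(x,z)\colon P'\to\mathbf A^{n+m}$ is étale;
* $V_0$ is smooth, $b\in\widetilde F(V_0)$, and $E$ is the zero set of $x_n$ on $V_0$;
* on $V_0\setminus E$, the map $g$ is an open immersion into $B_0$ and the map $x$ is étale.

*Step 2: a family of tubular neighbourhoods.* Let $\Sigma$ be the affine space with coordinates $\sigma_{ij}$, for $1\le i<n$ and $1\le j\le m$. Define $\Phi_0\colon V_0\times\mathbf A^m\times\Sigma\to\mathbf A^{n+m}\times\Sigma$ by
$$\Phi_0(w,t,\sigma)=\Big(\big(x_i(w)+\textstyle\sum_j\sigma_{ij}t_j^2\big)_{i<n},\ x_n(w),\ f(w)+t,\ \sigma\Big).$$
Put $T=P'\times\Sigma$, $B=B_0\times\Sigma$ and $C=V_0\times0\times\Sigma$. The restriction of $\Phi_0$ to $C$ lifts to $g\times\mathrm{id}\colon C\to T$. Since $T$ is étale over $\mathbf A^{n+m}\times\Sigma$, this extends to a lift
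$$\Phi\colon R\to T$$
of $\Phi_0$ on a Nisnevich neighbourhood $R$ of $C$. As $\Phi$ preserves $x_n$, it pulls the modulus of $T$ back to the modulus that $R$ inherits from $V_0$.

Let $C^\circ\subset C$ and $B^\circ\subset B$ be the open subsets where $x_n\ne0$. The perturbation in $\Phi_0$ is quadratic in $t$, so $\Phi$ is étale along $C^\circ$. It also maps $C^\circ$ isomorphically onto $B^\circ$. By excision, the class
$$\beta=[b\,|\,t]\in H^m_C(R,G)$$
therefore determines a class $\beta'\in H^m_{B^\circ}(T[1/x_n],G)$. For $\sigma=0$, near the generic point of $V_0$, the map $\Phi$ is the morphism over $Y$ given by $z=f+t$. Hence the restriction of $\beta'$ to $\sigma=0$ has generic value $\operatorname{cl}(b)$.

*Step 3: $\Phi$ is quasi-finite at the generic point $c$ of $E\times0\times\Sigma$.* Let $(w_0,0,\sigma)$ be a geometric point over $c$. A point $(w,t,\sigma)$ in the same fibre of $\Phi_0$ satisfies $w\in E$, $t=f(w_0)-f(w)$, and
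$$x_i(w)-x_i(w_0)+\sum_j\sigma_{ij}t_j^2=0\qquad(1\le i<n).\tag{3.1}$$
There are finitely many solutions with $t=0$, because $(x,f)\colon V_0\to\mathbf A^{n+m}$ is quasi-finite.

For each $w$ with $t\neq0$, the equations (3.1) are $n-1$ independent affine conditions on $\sigma$. Since $\dim E=n-1$, the solutions $(w,\sigma)$ with $t\ne0$ form a scheme of dimension at most $\dim\Sigma$ over $k(w_0)$. Its generic fibre over $\Sigma$ is finite. As our $\sigma$ is generic over $k(w_0)$, this proves the claim.

*Step 4: conclusion.* The point $q=\Phi(c)$ is the only point of codimension one in $B$ outside $B^\circ$. By Step 3, the map $\psi\colon R^h_c\to T^h_q$ is finite. Both schemes are regular of dimension $m+1$, so $\psi$ is surjective. It preserves the modulus, so the transpose of its graph gives a morphism of Nisnevich sheaves $\psi_*G_{R^h_c}\to G_{T^h_q}$. Since $\psi_*$ is exact, we obtain
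$$\operatorname{Tr}\colon H^m_C(R^h_c,G)\to H^m_{\psi^{-1}B}(R^h_c,G)=H^m_B(T^h_q,\psi_*G)\to H^m_B(T^h_q,G).$$

The map $C\to B$ is finite, and $c$ is its only point over $q$. So $C\times_RR^h_c=C\times_TT^h_q$. This scheme is a henselian trait. Its generic point maps isomorphically to the unique generic point $\eta$ of $B\times_TT^h_q$, and $\psi$ is étale there.

Over the henselization at $\eta$, the source of $\psi$ splits into local schemes. The class $\beta$ is supported on one of them, and $\psi$ restricts to an isomorphism on that one. Hence $\operatorname{Tr}\beta$ and $\beta'$ agree at $\eta$.

Thus $\beta'$ is regular at $q$. By (2.2) it extends to a class in $H^m_B(T,G)$. Restricting to $\sigma=0$ gives a class in $H^m_{B_0}(P',G)$ with generic value $\operatorname{cl}(b)$. ∎

### 3.3. Proof of Theorem 3.1

We may assume that $Y$ is connected of positive dimension, so that $W$ is integral. Cover $W$ by finitely many affine open subsets. Let $f_1,\dots,f_m\in k(Y)^\times$ contain generators of each of their coordinate rings, and form $G$ and $V$ as above.

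We claim that the rational map $r\colon V\dashrightarrow W$ is a morphism. Let $p\in V$, and choose a valuation ring of $k(Y)$ dominating $\mathcal O_{V,p}$. Since $\pi$ is proper, this ring contains the coordinate ring of one of the chosen open subsets. For each generator $f_j$ of that coordinate ring, either $f_j$ or $1/f_j$ lies in $\mathcal O_{V,p}$. In the second case $1/f_j$ is a unit of the valuation ring, hence of $\mathcal O_{V,p}$. So $f_j\in\mathcal O_{V,p}$ in both cases, and $r$ is defined at $p$.

Let $W'$ be étale over $W$ and let $b\in\widetilde F(W')$. The pullback of $b$ to $V'=V\times_WW'$ satisfies the hypothesis of Proposition 3.3, by functoriality of $\widetilde F$. So $\operatorname{cl}$ defines a morphism of sheaves $\widetilde F_W\to r_*\mathcal H$.

Since $\mathcal H$ is the lowest local cohomology sheaf along $V$, there is a natural map $\mathcal H\to G_P[m]$. Using Lemma 3.2(1), we obtain
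$$R\pi_*\widetilde F_W\to R\pi_*Rr_*\mathcal H\to R\mathrm{pr}_*G_P[m]\to R^m\mathrm{pr}_*G_P\xrightarrow{\kappa^{-1}}\widetilde F_Y.$$
The composite with $\widetilde F_Y\to R\pi_*\widetilde F_W$ is an endomorphism of the sheaf $\widetilde F_Y$. By Lemma 3.2(2), it is the identity at the generic points of every étale $Y$-scheme. Hence it is the identity. ∎

## 4. Reciprocity for cohomology presheaves

In this section we prove Theorem 1.1. Fix $F\in\mathbf{RSC}_{\rm Nis}$.

**Lemma 4.1.** *For $X\in\mathbf{Sm}$ we have $H^i_{\rm Zar}(X,F)=H^i_{\rm Nis}(X,F)$.*

*Proof.* We use the effacement theorem [CTHK97, Thms. 5.1.10 and 6.2.5]. It applies to a cohomology theory with supports that has the following three properties:

* Nisnevich excision;
* transfers for finite extensions of $k$;
* for $U$ open in an affine space, and with supports pulled back from $U$, restriction from $\mathbf P^1_U$ to $\mathbf A^1_U$ is the composite of $i_\infty^*$ and pullback from $U$.

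For such a theory, the cohomology of a local ring of a smooth scheme injects into that of its fraction field.

The first two properties hold for $H^*_{\rm Nis}(-,F)$. Theorem 2.1(2) holds with supports by the five lemma. It gives the third property with $i_1^*$ in place of $i_\infty^*$. Applied to $(\mathbf P^1,0)$, it also gives $i_1^*=i_\infty^*$ on the cohomology of $\mathbf P^1_U$.

Fields have no higher Nisnevich cohomology, so the higher direct images of $F$ on $X_{\rm Zar}$ vanish. ∎

The next lemma is a standard property of relative Riemann–Zariski spaces; compare [Tem11].

**Lemma 4.2.** *Let $(\overline X,D)$ be a modulus pair with interior $X$. Every class in $H^i_{\rm Zar}(X,F)$ comes from $H^i_{\rm Zar}(W,j_{W*}F)$ for some modification $W$, where $j_W\colon X\to W$ is the inclusion.*

*Proof.* Let $\mathfrak Z$ be the limit of the topological spaces $W$, and let $j\colon X\to\mathfrak Z$ be the inclusion. For $z\in\mathfrak Z$, let $X_z$ be the set of points of $X$ specializing to $z$. It is a cofiltered intersection of nonempty open subsets of $X$, so it is nonempty and quasi-compact.

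Suppose that $X_z$ has two distinct closed points, with closures $Z_1,Z_2$ in $X$. Then $Z_1\cap Z_2\cap X_z=\emptyset$. By compactness, there are a modification $W$ and an open neighbourhood $U\subset W$ of the image of $z$ with $Z_1\cap Z_2\cap U=\emptyset$.

Let $I$ be the sum of the ideals of the closures of $Z_1$ and $Z_2$ in $W$. On $U$ it contains some power $I_D^N$ of the ideal of $D$. The blow-up of $I+I_D^N$ is a modification on which the two closures are disjoint over $U$. But both contain the image of $z$, a contradiction.

Thus $X_z$ is the spectrum of a local ring of $X$, and $R^qj_*F=0$ for $q>0$. By continuity of cohomology on spectral spaces [Stacks, Tag 0A37],
$$H^i_{\rm Zar}(X,F)=H^i(\mathfrak Z,j_*F)=\varinjlim_WH^i_{\rm Zar}(W,j_{W*}F).\qquad∎$$

*Proof of Theorem 1.1.* The two presheaves coincide by Lemma 4.1. Let $X\in\mathbf{Sm}$ and $a\in H^i(X,F)$. By Lemma 4.2, we can choose a proper modulus pair $(\overline X,D)$ with interior $X$ such that $a$ comes from $H^i_{\rm Zar}(\overline X,j_*F)$.

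By (2.1), the sheaf $j_*F$ is the union of the sheaves $\widetilde F_{(\overline X,nD)}$. So $a$ is the restriction of a class $\tilde a\in\mathbb H^i(\mathcal X)$, where $\mathcal X=(\overline X,nD)$ for some $n$. We claim that $\mathcal X$ is a modulus for $a$.

Let $S\in\mathbf{Sm}$, put $\mathcal Y=(S,\emptyset)\otimes\overline\square$, and let $Z\in\underline{\mathbf M}\mathbf{Cor}(\mathcal Y,\mathcal X)$. By Theorem 2.2, $Z^*\tilde a$ is represented in $H^i(W,\widetilde F_W)$ for a modification $W$ of the smooth pair $\mathcal Y$. Its restriction to $S\times\mathbf A^1$ is $Z^*a$.

The left inverse of Theorem 3.1 is the identity over $S\times\mathbf A^1$. Applying it, we find that $Z^*a$ comes from $H^i(S\times\mathbf P^1,\widetilde F_{\mathcal Y})$. This group is $H^i(S,F)$ by Theorem 2.1(2). Hence $Z^*a$ is pulled back from $S$, and $i_0^*Z^*a=i_1^*Z^*a$. ∎

## 5. Extensions of reciprocity sheaves

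In this section we characterize reciprocity sheaves by conditions that pass to extensions.

### 5.1. Uniform continuity

We call $E\in\mathbf{NST}$ *unramified* if, for every $X\in\mathbf{Sm}$ and $x\in X$, we have $H^0_x(X,E)=0$ when $x$ has codimension at least one, and $H^1_x(X,E)=0$ when $x$ has codimension at least two. Sections of such a sheaf are determined by their generic values. A section on a dense open subset extends as soon as it extends over the henselizations at the points of codimension one. We call $E$ *$\mathbf P^1$-invariant* if $E(X)=E(X\times\mathbf P^1)$ for all $X$.

Let $\mathcal O$ be a henselian discrete valuation ring, essentially smooth over $k$, with fraction field $L$ and normalized valuation $v$. For unramified $E$, put
$$E(\mathcal O)^0=\ker\big(E(\mathcal O)\to E(\mathcal O/\mathfrak m)\big)\subset E(L).$$
We call $\mathcal O$ a *test ring* if its residue field is infinite. Let $X$ be smooth and affine, and choose generators $x_1,\dots,x_\ell$ of its coordinate ring. For $\xi,\xi'\in X(L)$, put
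$$h(\xi)=\max\{0,-v(x_1(\xi)),\dots,-v(x_\ell(\xi))\},\qquad v(\xi'-\xi)=\min_jv\big(x_j(\xi')-x_j(\xi)\big).$$

**Definition 5.1.** A section $a\in E(X)$ is *uniformly continuous* if there is $n\geq 1$ such that, for every test ring $\mathcal O$ and all $\xi,\xi'\in X(L)$,
$$v(\xi'-\xi)>n\,h(\xi)\quad\Longrightarrow\quad a(\xi')-a(\xi)\in E(\mathcal O)^0.$$
The sheaf $E$ is uniformly continuous if all its sections on smooth affine schemes are.

A change of generators only changes $n$. We can now state the criterion.

**Theorem 5.2.** *A sheaf $E\in\mathbf{NST}$ lies in $\mathbf{RSC}_{\rm Nis}$ if and only if it is unramified, $\mathbf P^1$-invariant and uniformly continuous.*

We first express moduli in terms of curves. Consider a function field $K$ over $k$, a regular proper integral $K$-curve $C$, and a point $\nu\in X(K(C))$. For a closed point $P\in C$, let $h_P$ be $h(\nu)$ computed with $v_P$. For $N\ge1$, say that $a\in E(X)$ satisfies $(\mathrm M_N)$ if
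$$\sum_Pv_P(g)\operatorname{Tr}_{K(P)/K}a(\nu(P))=0\quad\text{in }E(K)\tag{5.1}$$
for all such data and all $g\in K(C)^\times$ with $v_P(g-1)\ge Nh_P$ whenever $h_P>0$.

**Lemma 5.3.** *Let $E$ be unramified. Let $\overline X$ be the closure of $X$ in $\mathbf P^\ell$, and let $H$ be its hyperplane section at infinity. Then $a$ has modulus $(\overline X,NH)$ if and only if it satisfies $(\mathrm M_N)$.*

*Proof.* The identity defining a modulus can be checked at a generic point $\operatorname{Spec}K$ of $S$. There, the normalized closure of a prime correspondence as in §2.1 is a curve $C$ with a point $\nu$ and a finite map $t\colon C\to\mathbf P^1_K$. The inequality of divisors reads $-v_P(t)\ge Nh_P$ whenever $h_P>0$. Conversely, such data spread out to a correspondence over a smooth model of $K$. The substitution $g=t/(t-1)$ turns the identity into (5.1), and constant functions $g$ impose no condition. ∎

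### 5.2. Continuity in extensions

**Proposition 5.4.** *Let $0\to F'\to E\to F''\to0$ be an exact sequence of unramified sheaves in $\mathbf{NST}$. If $F'$ is uniformly continuous and $F''$ has reciprocity, then $E$ is uniformly continuous.*

The idea is to use a rational equivalence to replace two nearby points by integral points with equal reductions.

*Proof.* *Step 1: passage to an ultraproduct.* Suppose that $a\in E(X)$ is not uniformly continuous. For each $n$, choose a test ring $\mathcal O_n$ and points $\xi_n,\xi_n'$ with $v(\xi_n'-\xi_n)>n\,h(\xi_n)$ and
$$a(\xi_n')-a(\xi_n)\notin E(\mathcal O_n)^0.\tag{5.2}$$
Necessarily $h(\xi_n)>0$ and $\xi_n\neq\xi_n'$. Fix a nonprincipal ultrafilter; "almost all $n$" will refer to it.

The ultraproduct $\mathcal O^*$ of the $\mathcal O_n$ is a henselian valuation ring with infinite residue field. Let $\mathfrak m$ be its maximal ideal, and choose $\varpi\in\mathfrak m$ of valuation $(h(\xi_n))_n$. Then
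$$\Lambda=\mathcal O^*[1/\varpi]$$
is a henselian valuation ring, with maximal ideal $\mathfrak n=\bigcap_j\varpi^j\mathcal O^*\subset\mathfrak m$. Our sequences define distinct points $\xi,\xi'\in X(\Lambda)$ that are congruent modulo $\mathfrak n$.

Uniform continuity of $F'$ has the following consequence.

$(*)$ Let $T$ be smooth and affine, let $b\in F'(T)$, and let $\tau,\tau'\in T(\Lambda)$ be congruent modulo $\mathfrak n$. Represent them by sequences $(\tau_n)$ and $(\tau_n')$. Then $b(\tau_n')-b(\tau_n)\in F'(\mathcal O_n)^0$ for almost all $n$.

Indeed, $h(\tau_n)$ is bounded by a fixed multiple of $h(\xi_n)$ for almost all $n$, while $v(\tau'_n-\tau_n)$ exceeds any given multiple for almost all $n$.

*Step 2: a family of rational functions.* Shrink $X$ around the image of the closed point of $\operatorname{Spec}\Lambda$. By Zariski's main theorem, we may assume that $X=X^+[1/\theta]$, where $X^+$ is integral and has a finite map $\pi\colon X^+\to\mathbf A^d$ that is étale on $X$. Choose a nonzero polynomial $\Delta$ on $\mathbf A^d$ with $\pi^{-1}\{\Delta\ne0\}\subset X$.

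The diagonal is open and closed in $X^+\times_{\mathbf A^d}X$. Lift its characteristic function to a function $\psi$ on $X^+\times X$. From now on, use generators of $\mathcal O(X^+)$ together with $1/\theta$ as generators for $X$. The image $\bar a\in F''(X)$ of $a$ satisfies $(\mathrm M_N)$ for some $N$.

For $(x,w,w')\in B=X\times\mathbf A^d\times\mathbf A^d$, put
$$c(u)=\pi(x)+uw+u^2w'.$$
Let $C\subset C^+$ be the pullbacks of $X\subset X^+$ along $c\colon\mathbf A^1\times B\to\mathbf A^d$. Then $C$ is a smooth curve over $B$, and $x$ defines a section over $u=0$.

For an integer $M\ge1$, let $T_0\subset B\times\mathbf A^M$ be the open subset where the new coordinates $u_1,\dots,u_M$ are distinct and nonzero and satisfy $\Delta(c(u_j))\ne0$. Over $T_0$, let $\Pi\subset C$ be the union of the section $x$ and the fibres over $u=u_1,\dots,u_M$. This divisor is finite étale over $T_0$. Put
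$$\varphi=\theta^N\psi(-,x),\qquad r=\frac{\varphi}{u\prod_j(u-u_j)}.$$
By the choice of $\psi$, the function $r/\theta^N$ is regular on $C^+\setminus\Pi$, and $r$ has at most simple poles along $\Pi$.

We fix $M$ so large that
$$v_P(r)>0\quad\text{and}\quad v_P(r)\ge Nh_P\tag{5.3}$$
at every point $P$ at infinity of the generic fibre of $C$ over $T_0$. For $P$ over $u=\infty$ this holds for large $M$, since $C$ and $\varphi$ are defined over $B$. The other points $P$ lie over $C^+\setminus C$. There $h_P=v_P(\theta)>0$, so (5.3) holds for every $M$. These inequalities persist under extension of the constant field.

Over $T_0\times\mathbf A^1$, with new coordinate $\epsilon$, let $Z\subset C$ be the zero scheme of the section $1-\epsilon r$ of $\mathcal O(\Pi)$. For $\epsilon=0$ it equals $\Pi$.

*Step 3: two points of the parameter space.* Let $\eta\in\mathfrak n$ generate the ideal spanned by the coordinates of $\pi(\xi')-\pi(\xi)$. It is nonzero because $\pi$ is étale on $X$. Since $\mathcal O^*/\mathfrak m$ is infinite, there is $o\in\mathbf A^d(\mathcal O^*)$ with $\Delta(o)$ a unit. As $1-\eta$ is a unit, we can solve
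$$w+\eta w'=\frac{\pi(\xi')-\pi(\xi)}{\eta},\qquad w+w'=o-\pi(\xi)$$
in $\Lambda^d$. With $x=\xi$, this gives $c(\eta)=\pi(\xi')$ and $c(1)=o$.

Take $l\geq 0$ with $\varpi^lw$ and $\varpi^lw'$ in $(\mathcal O^*)^d$, and put $u_j=1+\varpi^{l+j}$. Then $c(u_j)\in\mathbf A^d(\mathcal O^*)$ is congruent to $o$ modulo $\mathfrak m$. The $u_j$ and their differences are units of $\Lambda$, so we have defined a point $\tau_0\in T_0(\Lambda)$. The fibres of $\pi$ over the points $c(u_j)$ together form $\operatorname{Spec}A$, for a finite étale $\mathcal O^*$-algebra $A$. Let $\zeta\in X(A)$ be the tautological point.

The point $\xi'$ lies on $C$ over $u=\eta$, and $\varphi(\xi')$ is a unit of $\Lambda$. Put
$$\epsilon'=\frac{\eta\prod_j(\eta-u_j)}{\varphi(\xi')}\in\mathfrak n,\qquad\tau=(\tau_0,0),\qquad\tau'=(\tau_0,\epsilon').$$
Then $\xi'$ lies in the fibre $Z_{\tau'}$.

*Step 4: the relation.* The map $Z\to T_0\times\mathbf A^1$ is étale along $\epsilon=0$. Let $s$ be the common image of the closed point under $\tau$ and $\tau'$. There are a connected affine Nisnevich neighbourhood $T$ of $s$ and an open and closed subscheme $Z'\subset Z_T$ that is finite étale over $T$ and contains the whole fibre over $s$. Since $\Lambda$ is henselian, $\tau$ and $\tau'$ lift to congruent points of $T(\Lambda)$.

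By (5.3), over the generic point of $T$, the cycle $Z-\Pi$ is the divisor of $1-\epsilon r$ on the compactified curve. It has degree zero, and $\deg Z'=\deg\Pi$. So $Z'=Z$ over the generic point.

Let $\rho\in\mathbf{Cor}(T,X)$ be the image of $Z'-\Pi$. Condition $(\mathrm M_N)$, applied to each component of the curve, gives $\rho^*\bar a=0$. Hence $b=\rho^*a$ lies in $F'(T)$.

We have $Z'_\tau=\Pi_\tau=\Pi_{\tau'}=\operatorname{Spec}\Lambda\sqcup\operatorname{Spec}A_\Lambda$, mapping to $X$ by $\xi$ and $\zeta$. The finite étale $\Lambda$-scheme $Z'_{\tau'}$ has the same reduction, so it is isomorphic to this one. It maps to $X$ by $\xi'$ and by a point $\zeta'\in X(A_\Lambda)$ congruent to $\zeta$ modulo $\mathfrak nA_\Lambda=\mathfrak nA$. Thus $\zeta'\in X(A)$ and $\zeta'\equiv\zeta$ modulo $\mathfrak mA$.

All these data are finitely presented. By Łoś's theorem, for almost all $n$ there are a finite étale $\mathcal O_n$-algebra $A_n$ and points $\zeta_n,\zeta_n'\in X(A_n)$ with equal reductions, such that $b(\tau_n)=0$ and
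$$b(\tau_n')=a(\xi_n')-a(\xi_n)+\operatorname{Tr}_{A_n/\mathcal O_n}\big(a(\zeta_n')-a(\zeta_n)\big).$$
The trace lies in $E(\mathcal O_n)^0$. So does the left-hand side for almost all $n$, by $(*)$. This contradicts (5.2). ∎

### 5.3. From continuity to a modulus

Let $E$ be unramified, and let $a\in E(X)$ be uniformly continuous with constant $n$. Let $K$ be a function field over $k$, and let $\mathcal O_0=K\{s\}$, with fraction field $L_0$. Let $\lambda$ be the $K$-automorphism $s\mapsto s/(1+s)$ of $\mathcal O_0$.

**Lemma 5.5.** *Let $\mathcal O_0\subset\mathcal O$ be a finite extension of discrete valuation rings whose ramification index $e$ is invertible in $k$. Let $\xi\in X(L)$ satisfy $(n+1)h(\xi)<e$, and put $b=\operatorname{Tr}_{L/L_0}a(\xi)$. Then $\lambda b-b\in E(\mathcal O_0)^0$.*

*Proof.* Let $K_1$ be the residue field of $\mathcal O$. Suppose first that $K$ is infinite and $K_1/K$ is separable. In this part, $K$ may be any field that is essentially smooth over $k$.

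We can write $\mathcal O=K_1\{\varpi\}$, with $s=u\varpi^e$ and $u\in K_1^\times$. The $K_1$-automorphism $\alpha\colon\varpi\mapsto\varpi(1+s)^{-1/e}$ extends $\lambda$. It satisfies $v(\alpha f-f)\ge v(f)+e$ for all $f\in L$. Therefore
$$v(\alpha\xi-\xi)\ge e-h(\xi)>n\,h(\xi),$$
and so $a(\alpha\xi)-a(\xi)\in E(\mathcal O)^0$. The trace of this element is $\lambda b-b$. Finally, the trace maps $E(\mathcal O)^0$ into $E(\mathcal O_0)^0$, since it specializes to $e\operatorname{Tr}_{K_1/K}$.

In general, we deform the inclusion. Choose a separating transcendence basis $y_1,\dots,y_d$ of $K/k$. Choose $z_1,\dots,z_d\in\mathcal O$ whose residues form a separating transcendence basis of $K_1/k$. Put $A=\mathcal O_0\{\sigma\}$ and $B=\mathcal O\{\sigma\}$. By Hensel's lemma, there is a local $k$-homomorphism
$$\iota\colon A\to B,\qquad y_j\mapsto y_j+\sigma z_j,\quad s\mapsto s,\quad\sigma\mapsto\sigma,$$
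which reduces modulo $\sigma$ to the given inclusion. It is quasi-finite between henselizations of smooth schemes at points of codimension two. Hence it is finite and flat.

Let $b_\sigma\in E(A[1/s])$ be the trace along $\iota$ of $a(\xi)\in E(B[1/s])$. Its restriction to $\sigma=0$ is $b$. Extend $\lambda$ to $A$ by fixing $\sigma$.

There is exactly one prime of $B$ over $(s)$, and its ramification index is $e$. The residue fields at these primes are infinite. Their extension is separable, because the Jacobian determinant $\det(\partial y_i/\partial z_j+\sigma\delta_{ij})$ is a monic polynomial in $\sigma$, hence nonzero. The first case therefore gives
$$\lambda b_\sigma-b_\sigma\in E(A^h_{(s)})^0.$$
Since $E$ is unramified, $\lambda b_\sigma-b_\sigma$ lies in $E(A)$ and vanishes on $A/(s)$. Restricting to $\sigma=0$ proves the lemma. ∎

**Proposition 5.6.** *If $E$ is also $\mathbf P^1$-invariant, then $a$ satisfies $(\mathrm M_{n+4})$.*

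*Proof.* Let $C,\nu,g$ be as in $(\mathrm M_{n+4})$. For each $P$ with $h_P>0$, choose
$$e_P\in\{(n+2)h_P,\ (n+2)h_P+1\}$$
invertible in $k$. Then $e_P<v_P(g-1)$. By weak approximation, there is $g_1$ with $v_P(g_1-1)=e_P$ at all these points. The function $g/g_1$ has the same property. Since the sum (5.1) is additive in $g$, we may assume that $v_P(g-1)=e_P$ whenever $h_P>0$, and that $g$ is not constant.

Let $t=g/(g-1)\colon C\to\mathbf P^1_K$. The map $\nu$ is regular over $\mathbf A^1_K$, so we can form
$$b=\operatorname{Tr}_t(\nu^*a)\in E(\mathbf A^1_K).$$
The sum (5.1) equals $b(0)-b(1)$. In the coordinate $s=1/t$, the translation $t\mapsto t+1$ is $\lambda$.

Over $L_0$, the section $b$ is a sum of local traces $b_P$, one for each pole $P$ of $t$. If $h_P>0$, the ramification index at $P$ is $e_P$, and Lemma 5.5 gives $\lambda b_P-b_P\in E(\mathcal O_0)^0$. If $h_P=0$, the same holds because $b_P\in E(\mathcal O_0)$ and $\lambda$ is trivial on the residue field.

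Thus $\lambda b-b$ extends to $\mathbf P^1_K$ and vanishes at infinity. By $\mathbf P^1$-invariance it is zero, so $b(1)=b(0)$. ∎

*Proof of Theorem 5.2.* A reciprocity sheaf is unramified and $\mathbf P^1$-invariant by Theorem 2.1. It is uniformly continuous by Proposition 5.4, applied with $F'=0$.

Conversely, suppose that $E$ has the three properties. By Proposition 5.6 and Lemma 5.3, every section on a smooth affine scheme has a modulus. The subpresheaf with transfers generated by these sections therefore lies in $\mathbf{RSC}$. Its sheafification is $E$, so $E\in\mathbf{RSC}_{\rm Nis}$. ∎

**Corollary 5.7.** *The category $\mathbf{RSC}_{\rm Nis}$ is a Serre subcategory of $\mathbf{NST}$. If $E\in\mathbf{PST}$ is an extension of two objects of $\mathbf{Rec}$, then $E_{\rm Nis}\in\mathbf{RSC}$. If moreover $E$ is separated for the Nisnevich topology, then $E\in\mathbf{RSC}$.*

*Proof.* Stability under subobjects and quotients follows from the facts recalled in §2.1. Let $0\to F'\to E\to F''\to0$ be exact in $\mathbf{NST}$, with $F',F''\in\mathbf{RSC}_{\rm Nis}$.

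The long exact sequences of local cohomology show that $E$ is unramified. The functor sending $E$ to the kernel of $i_\infty^*\colon E(X\times\mathbf P^1)\to E(X)$ is left exact, so $E$ is $\mathbf P^1$-invariant. By Theorem 5.2 and Proposition 5.4, $E$ is uniformly continuous. Hence $E\in\mathbf{RSC}_{\rm Nis}$ by Theorem 5.2.

For the remaining assertions, sheafification is exact and sends $\mathbf{Rec}$ into $\mathbf{RSC}_{\rm Nis}$, by [KSY16, Thm. 7] and [KSY22, Thm. 2]. A separated presheaf embeds in its sheafification. ∎

### 5.4. Open questions

The proofs in this section test moduli at generic points, so they say nothing about sections that vanish locally. We do not know whether $\mathbf{Rec}$ and $\mathbf{RSC}$ are closed under all extensions in $\mathbf{PST}$.

By Corollary 5.7, the bounded complexes whose cohomology sheaves have reciprocity form a triangulated subcategory of $D(\mathbf{NST})$. It would be interesting to know whether their hypercohomology presheaves have reciprocity. By Theorem 1.1, this would follow from closure under extensions in $\mathbf{PST}$.

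## References

Where a paper has an arXiv version, statement numbers refer to that version.

[AS11] A. Abbes and T. Saito, *Ramification and cleanliness*, Tohoku Math. J. **63** (2011), 775–853.

[BRS22] F. Binda, K. Rülling and S. Saito, *On the cohomology of reciprocity sheaves*, Forum Math. Sigma **10** (2022), e72.

[CR15] A. Chatzistamatiou and K. Rülling, *Vanishing of the higher direct images of the structure sheaf*, Compos. Math. **151** (2015), 2131–2144.

[CTHK97] J.-L. Colliot-Thélène, R. Hoobler and B. Kahn, *The Bloch–Ogus–Gabber theorem*, Algebraic K-theory, Fields Inst. Commun. **16** (1997), 31–94.

[KMSY21] B. Kahn, H. Miyazaki, S. Saito and T. Yamazaki, *Motives with modulus, I: Modulus sheaves with transfers for non-proper modulus pairs*, Épijournal Géom. Algébrique **5** (2021), Art. 1.

[Koi23] J. Koizumi, *Blow-up invariance of cohomology theories with modulus*, arXiv:2306.14803.

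[KSY16] B. Kahn, S. Saito and T. Yamazaki, *Reciprocity sheaves*, with two appendices by K. Rülling, Compos. Math. **152** (2016), 1851–1898.

[KSY22] B. Kahn, S. Saito and T. Yamazaki, *Reciprocity sheaves, II*, Homology Homotopy Appl. **24** (2022), 71–91.

[MS23] A. Merici and S. Saito, *Cancellation theorems for reciprocity sheaves*, Algebr. Geom. **10** (2023); arXiv:2001.07902.

[RS22] K. Rülling and S. Saito, *Ramification theory for reciprocity sheaves, III, Abbes–Saito formula*, arXiv:2204.10637.

[Sai20] S. Saito, *Purity of reciprocity sheaves*, Adv. Math. **366** (2020), 107067.

[Stacks] The Stacks Project Authors, *The Stacks Project*.

[Tem11] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. **185** (2011), 1–42.

[Voe00] V. Voevodsky, *Cohomological theory of presheaves with transfers*, Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. **143** (2000), 87–137.
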